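\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator*{\avg}{avg}
\DeclareMathOperator{\Ad}{Ad}

\title[Time-changes at the critical regularity]{Time-Changes of Horocycle Flows at the Critical Regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a time-change of the horocycle flow of a hyperbolic surface of finite area has countable Lebesgue spectrum as soon as its generator is positive almost everywhere and belongs to the Sobolev space $W^{1/2}$. The exponent is optimal: for every compact surface there is a positive generator, H\"older of every exponent less than $1/2$, whose time-change is not weakly mixing. The first result also holds for unipotent flows on finite-volume homogeneous spaces with a spectral gap.
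\end{abstract}

\maketitle

\section{Introduction}

The horocycle flow of a hyperbolic surface of finite area has Lebesgue spectrum of countable multiplicity \cite{Pa}. Its correlations and ergodic integrals are well understood through the work of Ratner \cite{Ra2}, Burger \cite{Bu}, and Flaminio and Forni \cite{FF}. It is also loosely Bernoulli \cite{Ra1}, so a merely integrable change of speed can turn it into a flow with discrete spectrum. One may therefore ask how regular the generator $\alpha$ of a time-change must be for the spectrum to survive.

Mixing of differentiable time-changes was proved by Kushnirenko \cite{Ku} under a smallness condition on the geodesic derivative of $\alpha$, and by Marcus \cite{Ma} without it. Katok and Thouvenot conjectured that sufficiently smooth time-changes have countable Lebesgue spectrum (\cite{KT}, Conjecture 6.8). For compact surfaces and $\alpha\in W^r$ with $r>11/2$, Forni and Ulcigrai \cite{FU} proved that the maximal spectral type is Lebesgue. Fayad, Forni and Kanigowski \cite{FFK} then proved that the multiplicity is countable for smooth time-changes on compact surfaces. Tiedra de Aldecoa obtained absolute continuity independently by commutator methods \cite{T1}, \cite{T2}, and later in a regularity class slightly below $C^2$ \cite{T3}. For non-compact surfaces and for general unipotent flows, absolute continuity is known under Kushnirenko's condition \cite{T1}, \cite{Si}, and Simonelli \cite{Si} records the removal of this condition as an open problem. For recent results on rates of mixing of smooth time-changes see \cite{Rv1}, \cite{KR}, \cite{Rv2}.

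In this paper we determine the exact range of Sobolev exponents for which the conjecture holds. We prove that \emph{for every surface of finite area and every almost everywhere positive $\alpha\in W^{1/2}$, the time-change has countable Lebesgue spectrum} (Theorem~\ref{thm:main}). There is no smallness condition, and $\alpha$ need not be continuous, bounded, or bounded away from zero. The theorem covers all unipotent flows on quotients of semisimple linear groups without compact factors by irreducible lattices. Conversely, \emph{for every compact surface there is a positive $\alpha$, which lies in $C^r$ and in $W^r$ for all $r<1/2$, such that the time-change has a non-constant eigenfunction} (Theorem~\ref{thm:example}). Thus all positive generators in $W^r$ give countable Lebesgue spectrum if and only if $r\geq 1/2$, and the same is true for mixing and for weak mixing. On compact surfaces the critical H\"older exponent is $1/2$ as well, although we do not decide the case of the class $C^{1/2}$ itself.

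The earlier proofs rest on square-integrable decay of correlations or on a Mourre estimate, and both require uniform control of the shear. We instead compare the Fej\'er means of a spectral measure at consecutive scales in the $L^1$ norm, in which a small set of badly sheared orbits costs little. Two shears are used. The shear of geodesic arcs, which is the mechanism of \cite{Ma} and \cite{FU}, makes the Fej\'er means almost invariant under small dilations. At the critical regularity this happens only at most scales and with no rate, and it shows only that spectral measures have entropy dimension one.

The second shear is that of arcs of the opposite horocycle flow, and it is quadratic in time. An arc of length $S/T^2$ is stretched to length $S$ at time $T$, but it stays short up to time $T/\sqrt S$. Averaging over such arcs therefore costs a factor of about $S^{1/4}$, while it gains about $S^{-1/2}$ at frequencies where the spectral measure has dimension close to one. The resulting power saving upgrades dimension one to absolute continuity. For the multiplicity we follow \cite{FU} and \cite{FFK} in using thin flow-boxes with long return times, and we combine many such boxes with random signs.

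\subsubsection*{Structure of the paper}
Section~\ref{sec:def} fixes the setting. In Section~\ref{sec:erg} we compare the ergodic integrals of $\alpha$ along nearby orbits, and in Section~\ref{sec:shear} we deduce shearing estimates for the time-change. Section~\ref{sec:twist} contains the power saving. In Section~\ref{sec:spec} we prove the dimension estimate (\S\ref{ss:local}), absolute continuity (\S\ref{ss:ac}) and the main theorem (\S\ref{ss:mult}). The example is constructed in Section~\ref{sec:example}.

\section{Time-changes of horocycle flows}\label{sec:def}

Let
$$
U=\begin{pmatrix}0&1\\0&0\end{pmatrix},\quad X=\begin{pmatrix}1/2&0\\0&-1/2\end{pmatrix},\quad V=\begin{pmatrix}0&0\\1&0\end{pmatrix},
$$
so that $[U,V]=2X$, $[X,U]=U$, $[X,V]=-V$. Put $h_t=\exp tU$, $a_t=\exp tX$, $v_t=\exp tV$. Let $\Gamma$ be a lattice in a connected Lie group $G$ and let $m$ be the invariant probability measure on $M=\Gamma\backslash G$. We let $SL(2,\R)$ act on $M$ on the right through a non-trivial homomorphism into $G$. For $G=PSL(2,\R)$ the flow $x\mapsto xh_t$ is the classical horocycle flow. We write
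$$
\pi(g)f(x)=f(xg),\qquad I_J=\int_J\pi(h_w)\,dw,\qquad I_t=\int_0^t\pi(h_w)\,dw .
$$
The norm of $L^2(M,m)$ is $\|\cdot\|$. The Sobolev space $W^r$ is the domain of $(1-U^2-X^2-V^2)^{r/2}$, with norm $\|\cdot\|_r$. It is the usual Sobolev space when $G=PSL(2,\R)$; in general it involves only derivatives along $SL(2,\R)$.

We assume throughout that there are $C>0$ and $\gamma\in(0,1)$ such that
\begin{equation}\label{eq:gap}
\|I_tf\|\leq Ct^{1-\gamma}\|f\|_1\quad\text{for all $t>0$ and all $f\in W^1$ of zero average.}
\end{equation}
In particular the flow is ergodic. By the decay of matrix coefficients \cite{Ra2}, \cite{CHH}, this holds whenever the representation of $SL(2,\R)$ on the space $L^2_0(M,m)$ of zero-average functions is isolated from the trivial one. That is the case for every lattice in $PSL(2,\R)$. By the strong spectral gap property (see \cite{KM}, \cite{KS}) it is also the case for every irreducible lattice in a semisimple linear group without compact factors. On such quotients every non-trivial unipotent flow has the above form, by the Jacobson--Morozov theorem.

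Until Section~\ref{sec:example} we fix a function
$$
\alpha\in W^{1/2},\qquad \alpha>0\ \text{ almost everywhere},\qquad \int\alpha\,dm=1 .
$$
Implied constants may depend on $M$ and $\alpha$, and the parameter $T$ is always large. For almost every $x$ the function $\tau(x,t)=\int_0^t\alpha(xh_w)\,dw$ is an increasing homeomorphism of $\R$, with inverse $\bar\tau(x,\cdot)$. The time-change is defined by
$$
h^\alpha_{\tau(x,t)}(x)=xh_t .
$$
It preserves the measure $m_\alpha=\alpha m$ and is ergodic. We denote by $\|\cdot\|_\alpha$ and $\langle\cdot,\cdot\rangle$ the norm and the inner product of $L^2(M,m_\alpha)$, and we put $P_tf=f\circ h^\alpha_t=e^{itH}f$. Since $\bar\tau(x,t)=\int_0^t\alpha(h^\alpha_ux)^{-1}du$ and $\alpha\in L^2$,
\begin{equation}\label{eq:basic}
\int\bar\tau(x,t)\,dm_\alpha(x)=t,\qquad m_\alpha(B)\lesssim m(B)^{1/2}\quad(B\subset M).
\end{equation}
Interpolation between $L^2$ and $W^1$ gives, for $Y\in\{U,X,V\}$,
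\begin{equation}\label{eq:interp}
\|I_t(\alpha-1)\|\lesssim|t|^{1-\gamma/2},\qquad \|\pi(\exp rY)\alpha-\alpha\|\lesssim|r|^{1/2}.
\end{equation}

Now let $Y\in\{X,V\}$ and $g_r=\exp rY$. A matrix computation gives
\begin{equation}\label{eq:comm}
g_rh_{t_r}=h_t\,b_r(t),
\end{equation}
where
$$
\begin{aligned}
t_r&=e^{-r}t, & b_r(t)&=a_r &&\text{if } Y=X,\\
t_r&=t/(1-rt), & b_r(t)&=a_{2\log(1-rt)}\,v_{r(1-rt)} &&\text{if } Y=V \text{ and } rt<1.
\end{aligned}
$$
We call $g_r$ a \emph{$(T,S)$-move} if $Y=X$ and $|r|\leq S/T$, or if $Y=V$ and $|r|\leq S/T^2$. For such a move, with $S\leq T^{1/2}$, the function $t\mapsto t_r-t$ has derivative $O(S/T)$ on $[-9T,9T]$. The \emph{shear} between the orbits of $x$ and $xg_r$ is
\begin{equation}\label{eq:theta}
\Theta_r(x,t)=\tau(xg_r,t_r)-\tau(x,t)=t_r-t+E_r(x,t),
\end{equation}
where $E_r(\cdot,t)=(\pi(g_r)I_{t_r}-I_t)(\alpha-1)$. It satisfies
\begin{equation}\label{eq:cocycle}
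\Theta_r(x,t)-\Theta_{r'}(x,t)=\Theta_{r-r'}(xg_{r'},t_{r'}).
\end{equation}

\section{Ergodic integrals along nearby orbits}\label{sec:erg}

The following result says that half a derivative gives square-root cancellation in the error term $E_r$.

\begin{thm}\label{thm:erg}
{\rm(a)} Let $g_r$ be a $(T,S)$-move with $T^{-2}\leq S\leq T^{\gamma/2}$. For every interval $J\subset[-9T,9T]$,
$$
\big\|\osc_{t\in J}E_r(\cdot,t)\big\|\lesssim(S|J|/T)^{1/2}\log^2T+T^{-1}.
$$
In particular $\|E_r(\cdot,t)\|\lesssim S^{1/2}\log^2T$ for $|t|\leq9T$.

{\rm(b)} Let $Y=X$, fix $p\geq1$, and let $\varepsilon_k$ be the supremum of $\|E_r(\cdot,t)\|$ over $|r|\leq2^{p-k}$ and $0\leq t\leq 2^k$. Then $\sum_{k=1}^n\varepsilon_k^2=o(n)$.
\end{thm}

Put $Q(f)=\|f\|\,\|f\|_1$. In the next lemma we use the differential equation of Ratner \cite{Ra2} and Burger \cite{Bu}, keeping track of the Casimir parameter.

\begin{lemma}\label{lem:ode}
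There is an orthogonal splitting $L^2_0(M,m)=\bigoplus_{n\geq0}\cH_n$ into invariant subspaces such that, for $f\in\cH_n\cap W^1$ and $t>0$,
$$
4^n\|I_tf\|^2+\|I_tXf\|^2\lesssim
\begin{cases}2^nt\,Q(f)&\text{if } n\geq1,\\ (t+t^{2-\gamma})\,Q(f)&\text{if } n=0.\end{cases}
$$
\end{lemma}

\begin{proof}
The Casimir operator $\square=-X^2+X-UV$ is essentially self-adjoint and commutes with $\pi$. Let $\cH_0$ be its spectral subspace $\{|\square|<16\}$, and let $\cH_n=\{4^{n+1}\leq|\square|<4^{n+2}\}$ for $n\geq1$. Put $\nu=2^n$. We may assume that $f\in\cH_n$ is a non-zero smooth vector. Let
$$
\Phi(y)=I_1\pi(a_{-y})f=e^{-y}\pi(a_{-y})I_{e^y}f .
$$
For $t=e^y$ we have $\|\Phi(y)\|=\|I_tf\|/t\leq\|f\|$ and $\|\Phi'(y)\|=\|I_tXf\|/t$. Moreover
$$
\Phi''+\Phi'+\square\Phi=\mathcal R,\qquad \mathcal R(y)=-e^{-y}\pi(a_{-y})(\pi(h_{e^y})-1)Vf,
$$
so $\|\mathcal R(y)\|\leq2e^{-y}\|f\|_1$. Let $B(y)=\sup_{[y,y+1]}\|\Phi\|$. On the interval $[y,y+\epsilon]$, with $\epsilon\leq1/2$, we have $\sup\|\Phi'\|\leq2B/\epsilon+\epsilon\sup\|\Phi''\|$. By the equation,
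$\|\Phi'(y)\|\lesssim B/\epsilon+\epsilon(\nu^2B+e^{-y}\|f\|_1)$. Optimizing in $\epsilon$ gives
\begin{equation}\label{eq:landau}
\|\Phi'(y)\|^2\lesssim\nu^2B(y)^2+e^{-y}Q(f).
\end{equation}
Hence the bounds for $I_tXf$ follow from those for $I_tf$. For $n=0$ the latter is the product of \eqref{eq:gap} and the trivial bound $\|I_tf\|\leq t\|f\|$.

For $n\geq1$ let $Z=e^{y/2}\Phi$, so that $Z''+(\square-\frac14)Z=e^{y/2}\mathcal R$. We must show that $\|Z\|^2\lesssim Q(f)/\nu$, and we may treat the two signs of $\square$ separately.

Suppose $\square\geq16$ and define $y_0$ by $e^{y_0}=\|f\|_1/(\nu\|f\|)$. For $y\leq y_0$ the bound $\|Z\|\leq e^{y/2}\|f\|$ suffices. The energy $\mathcal E=(\|Z'\|^2+\|(\square-\frac14)^{1/2}Z\|^2)^{1/2}$ satisfies $\mathcal E'\leq2e^{-y/2}\|f\|_1$, and $\mathcal E(y_0)\lesssim e^{y_0/2}\nu\|f\|$ by \eqref{eq:landau}. Thus $\nu\|Z\|\lesssim\mathcal E\lesssim(\nu Q(f))^{1/2}$ for $y\geq y_0$.

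Suppose $\square\leq-16$ and let $\kappa=(\frac14-\square)^{1/2}\geq2\nu$. Since $Z=O(e^{|y|/2})$, the function $Z$ is the convolution of $e^{y/2}\mathcal R$ with $-(2\kappa)^{-1}e^{-\kappa|y|}$. So $\|Z\|\lesssim\nu^{-2}e^{-y/2}\|f\|_1$. We conclude by multiplying with $\|Z\|\leq e^{y/2}\|f\|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:erg}]
Let $J_r$ be the image of $J$ under $t\mapsto t_r$, and let $D=\pi(g_r)I_{J_r}-I_J$. The increment of $E_r$ over $J$ is $D(\alpha-1)$. For smooth $f$,
$$
\frac{d}{dr}\pi(g_r)I_{J_r}f=
\begin{cases}
\pi(g_r)I_{J_r}(X-1)f&\text{if } Y=X,\\
\pi(g_r)\big(I_{J_r}Vf-2\int_{J_r}w\,\pi(h_w)(X-1)f\,dw\big)&\text{if } Y=V.
\end{cases}
$$
In the second case we used $\Ad(h_{-w})V=V-2wX-w^2U$, the identity $\partial_rt_r=t_r^2$, and an integration by parts. Hence
\begin{equation}\label{eq:D}
\|Df\|\lesssim\min\Big\{\sup_{t\lesssim|J|}\|I_tf\|,\ \frac ST\sup_{t\lesssim|J|}\|I_t(X-1)f\|+\frac{S|J|}{T^2}\|f\|_1\Big\},
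\end{equation}
and the term with $\|f\|_1$ is absent if $Y=X$.

Let $f\in W^1$ have zero average. Its components $f^{(n)}\in\cH_n$ satisfy $\sum_nQ(f^{(n)})\leq Q(f)$, and the vectors $Df^{(n)}$ are orthogonal. Since $\min\{2^{-n},2^nS^2/T^2\}\leq S/T$ and $S\leq T^\gamma$, Lemma~\ref{lem:ode} gives
$$
\|Df\|\lesssim(S|J|/T)^{1/2}Q(f)^{1/2}+S|J|T^{-2}\|f\|_1 .
$$
Write $\alpha-1=\sum_{j\geq0}f_j$, where $f_j$ lies in the spectral subspace of $(1-U^2-X^2-V^2)^{1/2}$ for $[2^j,2^{j+1})$. Then
$$
\sum_jQ(f_j)<\infty,\qquad \|f_j\|\lesssim2^{-j/2},\qquad \|f_j\|_1\lesssim2^{j/2}.
$$
We use the preceding bound for $2^j\leq T^2/S$, and $\|Df_j\|\lesssim|J|\,\|f_j\|$ for the other $j$. This gives
$$
\|D(\alpha-1)\|\lesssim(S|J|/T)^{1/2}\log T .
$$
We pass to the oscillation by the Rademacher--Menshov argument. Bisect $J$ repeatedly, $O(\log T)$ times, until the pieces have length at most $T^{-3}$. In each generation the largest increment is at most the $\ell^2$ norm of all the increments, so its $L^2$ norm is $O((S|J|/T)^{1/2}\log T)$. The oscillation on a final piece $J'$ has norm $O(|J'|)$, so the largest of these oscillations has norm $O(T^{-1})$. This proves (a).

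For (b), let $\varepsilon_k[f]$ be defined like $\varepsilon_k$ with $f$ in place of $\alpha-1$. We let constants depend on $p$. By \eqref{eq:D} and Lemma~\ref{lem:ode},
$$
\varepsilon_k[f^{(n)}]^2\lesssim2^{-|k-n|}Q(f^{(n)})\quad(n\geq1),\qquad\varepsilon_k[f^{(0)}]^2\lesssim2^{-\gamma k}Q(f^{(0)}).
$$
Hence $\sum_k\varepsilon_k[f]^2\lesssim Q(f)$. We use this for $f_j$ with $j\leq2n$, and $\varepsilon_k[f_j]\lesssim2^k\|f_j\|$ for $j>2n$. Then
$$
\Big(\sum_{k\leq n}\varepsilon_k^2\Big)^{1/2}\lesssim1+\sum_{j\leq2n}Q(f_j)^{1/2}=o(n^{1/2}),
$$
because $\sum_jQ(f_j)$ converges.
\end{proof}

\section{Quantitative shearing}\label{sec:shear}

From now on
$$
S=T^\delta,\qquad\vartheta=S^{-1/100},
$$
where $\delta>0$ is small and depends only on $\gamma$. A quantity is \emph{negligible} if it is $O(T^{-c})$ for some $c>0$ which depends on $\gamma$ but not on $\delta$, once $\delta$ is small enough. The value of $c$ may change from line to line, and $\delta$ is chosen last. Thus a negligible quantity stays negligible when multiplied by a fixed power of $S$. A set is negligible if its $m$-measure is; by \eqref{eq:basic} so is its $m_\alpha$-measure.

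\begin{lemma}\label{lem:shadow}
Let $g_r$ be a $(T,S)$-move and let $|t|\leq4T$. For $x$ outside a negligible set and for all $|u|\leq T^{3/4}$, there are $|t'|\leq5T$ and $|\epsilon|\leq T^{-c}$ such that
$$
h^\alpha_{t+u}(xg_r)=h^\alpha_{t+u-\Theta_r(x,t)+\epsilon}(x)\,b_r(t').
$$
\end{lemma}

\begin{proof}
Apply \eqref{eq:interp} and Chebyshev's inequality at the points of a grid of mesh $T^{1-\gamma/8}$, and use the monotonicity of $\tau(x,\cdot)$. Outside a negligible set we get $|\tau(x,w)-w|\leq2T^{1-\gamma/8}$ for all $|w|\leq8T$, and the same bound at $xg_r$.

Define $t'$ by $\tau(xg_r,t'_r)=t+u$. Then $t'$ lies in an interval $J\ni t$ of length $O(T^{1-\gamma/8})$ which does not depend on $x$ or $u$. By \eqref{eq:comm} and \eqref{eq:theta},
$$
h^\alpha_{t+u}(xg_r)=xh_{t'}b_r(t'),\qquad\tau(x,t')=t+u-\Theta_r(x,t').
$$
By Theorem~\ref{thm:erg}(a) the oscillation of $\Theta_r$ on $J$ has negligible $L^2$ norm. So it is at most $T^{-c}$ outside a negligible set.
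\end{proof}

Let $\cF(N)$ be the class of Borel functions $f$ on $M$ such that, for all $x$ and $r$,
$$
|f|\leq1,\quad|f(xh_r)-f(x)|\leq|r|,\quad|f(xa_r)-f(x)|\leq|r|,\quad|f(xv_r)-f(x)|\leq N|r| .
$$
If $f\in\cF(T^{3/2})$, the factor $b_r(t')$ changes the value of $f$ by $O(ST^{-1/2})$, which is negligible. To deal with $\epsilon$, put $\omega_\eta(y)=\sup_{|u|\leq\eta}|f(h^\alpha_uy)-f(y)|$. Since $\omega_\eta(y)\leq\bar\tau(y,\eta)-\bar\tau(y,-\eta)$, formula \eqref{eq:basic} gives
\begin{equation}\label{eq:omega}
\int\omega_\eta\,dm_\alpha\leq2\eta .
\end{equation}
The operators $R_rF=\alpha^{-1/2}\pi(g_r)(\alpha^{1/2}F)$ form a unitary group on $L^2(M,m_\alpha)$. By \eqref{eq:interp} and the inequality $|\sqrt a-\sqrt b|^2\leq|a-b|$,
\begin{equation}\label{eq:R}
\|R_rF-\pi(g_r)F\|_\alpha\lesssim|r|^{1/4}\|F\|_\infty .
\end{equation}

\begin{cor}\label{cor:close}
Let $f\in\cF(T^{3/2})$ and let $g_r$, $t$, $u$ be as in Lemma~\ref{lem:shadow}. Then
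$$
\|R_rP_{t+u}f-P_tf\|_\alpha\lesssim\|\Theta_r(\cdot,t)-u\|^{1/4}+T^{-c}.
$$
\end{cor}

\begin{proof}
Let $\eta=\|\Theta_r(\cdot,t)-u\|^{1/2}$. By \eqref{eq:basic} the set where $|\Theta_r(x,t)-u|>\eta$ has $m_\alpha$-measure $O(\eta)$. Outside this set and a negligible one,
$$
|f(h^\alpha_{t+u}(xg_r))-f(h^\alpha_tx)|\leq\omega_{\eta+T^{-c}}(h^\alpha_tx)+T^{-c}.
$$
Now apply \eqref{eq:omega} and \eqref{eq:R}.
\end{proof}

Next we show that the shear along the opposite horocycle is well spread.

\begin{lemma}\label{lem:spread}
Let $Y=V$, $\vartheta T/5\leq|t|\leq5T$ and $w\geq1$. Then
$$
\sup_{|r|\leq S/T^2}m\{|\Theta_r(\cdot,t)|>30S\}\lesssim S^{-0.95},\qquad
\avg_{|r|\leq S/T^2}m\{|\Theta_r(\cdot,t)|\leq w\}\lesssim wS^{-0.95}.
$$
\end{lemma}

\begin{proof}
Since $|t_r-t|\leq26S$, the first bound follows from Theorem~\ref{thm:erg}(a) and Chebyshev's inequality. For the second let $z=|r|T^2\in[0,S]$. Then $v_r$ is a $(T,z)$-move and $|t_r-t|\gtrsim\vartheta^2z$. If $z\geq Cw\vartheta^{-2}$ with $C$ large, the condition $|\Theta_r|\leq w$ forces $|E_r|\gtrsim\vartheta^2z$. This event has measure $O(\vartheta^{-4}z^{-1}\log^4T)$. So the average is $O((w\vartheta^{-2}+\vartheta^{-4}\log^5T)/S)$.
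\end{proof}

Finally, correlations over short times can be read on a single orbit.

\begin{lemma}\label{lem:empirical}
There is $c_1\in(0,1/4)$, depending only on $\gamma$, such that for $f\in\cF(S^3)$ the function
$$
\Delta(y)=\sup_{|a|,|b|\leq T^{c_1}}\Big|\avg_{0\leq u\leq\sqrt T}f(h^\alpha_{u+a}y)\,\overline{f(h^\alpha_{u+b}y)}-\langle P_af,P_bf\rangle\Big|
$$
has negligible integral with respect to $m_\alpha$.
\end{lemma}

\begin{proof}
Let $T'=T^{\gamma/8}$, fix $|a|\leq T'$, and put $F=P_af\cdot\bar f-\langle P_af,f\rangle$. Then $|F|\leq2$ and $\int\alpha F\,dm=0$.

For $|r|\leq T'^{-3}$ and $g\in\{a_r,v_r,h_r\}$, the norm $\|\pi(g)P_af-P_af\|_\alpha$ is negligible. Indeed, $a_r$ and $v_r$ are $(T',1/T')$-moves, so Theorem~\ref{thm:erg}(a), Corollary~\ref{cor:close} and \eqref{eq:R} apply at scale $T'$. For $h_r$ we have $P_af(xh_r)=f(h^\alpha_{a+\tau(x,r)}x)$ with $\|\tau(\cdot,r)\|\lesssim|r|$, and we argue as in the corollary. Together with \eqref{eq:interp}, this shows that $\pi(g)(\alpha F)-\alpha F$ is negligible in $L^1(m)$. The same then holds for products of three such elements $g$.

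Mollifying along $SL(2,\R)$ at scale $T'^{-3}$, we obtain a zero-average function with $W^1$ norm $O(T^{3\gamma/8})$ and at negligible $L^1(m)$ distance from $\alpha F$. By \eqref{eq:gap}, the function $T^{-1/2}I_{\sqrt T}(\alpha F)$ is therefore negligible in $L^1(m)$. Now
$$
\Big|I_{\sqrt T}(\alpha F)(y)-\int_0^{\sqrt T}F(h^\alpha_uy)\,du\Big|\leq2\,|\tau(y,\sqrt T)-\sqrt T| .
$$
By \eqref{eq:interp} the bounded function $\avg_uP_uF$ is negligible in $L^1(m)$, hence also in $L^1(m_\alpha)$. Let its $L^1(m_\alpha)$ norm be $O(T^{-c_2})$, uniformly in $a$, where $c_2\leq\gamma/8$.

Take $c_1=c_2/4$. A translation of $u$ reduces the supremum to the case $b=0$, $|a|\leq2T^{c_1}$, with an error $O(T^{c_1-1/2})$. Restricting $a$ to a grid of mesh $\eta=T^{-c_1}$ gives a further error of at most
$$
2\eta+T^{-1/2}\int_{-\sqrt T}^{2\sqrt T}\omega_\eta(h^\alpha_uy)\,du,
$$
whose integral is $O(\eta)$ by \eqref{eq:omega}. It remains to sum over the $O(T^{2c_1})$ points of the grid.
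\end{proof}

\section{Twisted ergodic integrals: comparison of consecutive scales}\label{sec:twist}

Define spectral measures by $\langle P_tf,g\rangle=\int e^{i\lambda t}d\sigma_{f,g}(\lambda)$ and $\sigma_f=\sigma_{f,f}$. Let $K_T$ be the Fej\'er kernel, that is, the probability density with Fourier transform $(1-|t|/T)^+$. It satisfies $K_T(\lambda)\lesssim T/(1+T^2\lambda^2)$, and $K_T(\lambda)\gtrsim T$ for $|\lambda|\leq2/T$. The Fej\'er means are the mean squares of twisted ergodic integrals:
\begin{equation}\label{eq:fejer}
\sigma_f*K_T(\lambda)=\frac1{2\pi T}\Big\|\int_0^Te^{-i\lambda t}P_tf\,dt\Big\|_\alpha^2 .
\end{equation}
We write $F_k=\sigma_f*K_{2^k}$. If $I$ is an interval, $3I$ denotes the concentric interval three times as long, and similarly for other factors. The lower bound on the kernel gives
\begin{equation}\label{eq:mass}
\sigma_f(3I)\lesssim\int_IF_k\,d\lambda\qquad\text{if } |I|=2^{-k}.
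\end{equation}

Fix an integer $\Lambda\geq1$, on which constants may now depend. Call a dyadic interval $I$ \emph{light} if $\sigma_f(3I)\leq|I|^{0.9}$. Let $B_k$ be the union of the light intervals of length $2^{-\lfloor\delta k\rfloor}$ in $[-\Lambda,\Lambda)$. The key estimate of the paper is the following.

\begin{thm}\label{thm:step}
Let $T=2^k$, $S=T^\delta$ and $f\in\cF(S^3)$. Then
$$
\int_{B_k}|F_{k+1}-F_k|\,d\lambda\lesssim S^{-1/200}.
$$
\end{thm}

In this section $Y=V$. Let $M_S=\{\alpha\leq S^{1/100}\}$, so that $m_\alpha(M\setminus M_S)\lesssim S^{-1/100}$. We define a contraction of $L^2(M,m_\alpha)$ by
$$
AF=1_{M_S}\avg_{0\leq r\leq S/T^2}R_rF .
$$

\begin{lemma}\label{lem:dual}
If $f\in\cF(T^{3/2})$ and $\|f'\|_\alpha\leq1$, then
$$
\|\sigma_{f',f}*(K_{2T}-K_T)\|_{L^1}\lesssim S^{-1/200}+\Big(\frac{S^{0.55}}T\int_{\vartheta T/2\leq|t|\leq3T}\|AP_tf'\|_\alpha^2\,dt\Big)^{1/2}.
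$$
\end{lemma}

\begin{proof}
Let $L=TS^{-0.55}$. For $|r|\leq S/T^2$ the element $v_r$ is an $(L,S^{-0.1})$-move. So Theorem~\ref{thm:erg}(a) gives $\|\Theta_r(\cdot,u)\|\lesssim S^{-0.05}\log^2T$ for $0\leq u\leq L$. By Corollary~\ref{cor:close},
\begin{equation}\label{eq:short}
\|(1-A^*)P_uf\|_\alpha\lesssim S^{-1/200}\qquad(0\leq u\leq L).
\end{equation}

We may replace $K_{2T}-K_T$ by $\tilde K=K_{2T}-K_T-\vartheta(K_{2\vartheta T}-K_{\vartheta T})$ at a cost of $2\vartheta$. The Fourier transform of $\tilde K$ is supported in $\{\vartheta T\leq|t|\leq2T\}$. Let $\phi$ be a compactly supported function with $|\phi|\leq1$, and let $\beta=\phi*\tilde K$. Then $|\beta|\leq4$, and $\beta(\lambda)=\int\check\beta(t)e^{i\lambda t}dt$ with $\check\beta$ bounded and supported in the same set. We have
$$
\int\phi\cdot(\sigma_{f',f}*\tilde K)\,d\lambda=\langle\beta(H)f',f\rangle=\avg_{0\leq u\leq L}\langle P_u\beta(H)f',P_uf\rangle .
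$$
By \eqref{eq:short} the last expression is $\avg_u\langle AP_u\beta(H)f',P_uf\rangle+O(S^{-1/200})$.

Put $\Phi(t)=AP_tf'$ for $\vartheta T/2\leq|t|\leq3T$, and $\Phi(t)=0$ otherwise. Since $L\leq\vartheta T/2$,
$$
AP_u\beta(H)f'=\int\check\beta(t)\,\Phi(t+u)\,dt\qquad(0\leq u\leq L).
$$
By Plancherel's theorem the right side has norm at most $4\|\Phi\|$ in the space $L^2(\R;L^2(m_\alpha))$. So the average is at most $4L^{-1/2}\|\Phi\|$ in absolute value. Taking the supremum over $\phi$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:step}]
Let $I$ range over the light intervals which form $B_k$; they have length comparable to $1/S$. Put $\chi=1_{\bigcup2I}*K_{S^2}$. Then $0\leq\chi\leq1$. We have $1-\chi\lesssim1/S$ on $\bigcup\frac32I$, and $\chi\lesssim1/S$ outside $\bigcup3I$. Let
$$
f'=\chi(H)f=\int\check\chi(w)P_wf\,dw .
$$
Here $\check\chi$ is bounded and supported in $[-S^2,S^2]$. We have $\sigma_{f',f}=\chi\sigma_f$, and the measure $(1-\chi)\sigma_f$ contributes $O(1/S+S/T)$ to the integral over $B_k$. By Lemma~\ref{lem:dual} it is therefore enough to prove that
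\begin{equation}\label{eq:goal}
\avg_{0\leq u\leq\sqrt T}\|AP_{t+u}f'\|_\alpha^2\lesssim S^{-0.8}\qquad\text{for } \vartheta T/4\leq|t|\leq4T .
\end{equation}

Fix $t$. Let $\ell_x$ be the law of $\Theta_r(x,t)$ when $r$ is uniform in $[0,S/T^2]$. Let $\ell'_x$ and $\ell''_x$ be its restrictions to $\{|\theta|\leq T^{c_1}/2\}$ and $\{|\theta|\leq30S\}$. We claim that, up to an error which is negligible in mean square over $u$ and $x$,
\begin{equation}\label{eq:conv}
AP_{t+u}f'(x)=1_{M_S}(x)\iint\check\chi(w)\,f(h^\alpha_{t+u+w-\theta}x)\,d\ell'_x(\theta)\,dw .
\end{equation}
Since $\|\check\chi\|_{L^1}\lesssim S^2$, we may fix $r$ and $w$. By \eqref{eq:R} we may replace $R_r$ by $\pi(v_r)$. The set where $|\Theta_r(x,t)|>T^{c_1}/2$ is negligible, because $\|\Theta_r(\cdot,t)\|\lesssim S$. Outside it and outside the exceptional set of Lemma~\ref{lem:shadow}, the error is at most $T^{-c}+\omega_{T^{-c}}(h^\alpha_{t+u+w-\Theta_r(x,t)}x)$. The average of the last term over $u$ is at most
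$$
T^{-1/2}\int_{-\sqrt T}^{2\sqrt T}\omega_{T^{-c}}(h^\alpha_{t+u}x)\,du .
$$
So the claim follows from \eqref{eq:omega}.

Write $\hat\ell(\lambda)=\int e^{-i\lambda\theta}d\ell(\theta)$. Expanding the square, we find that the mean square over $u$ of the double integral in \eqref{eq:conv} is
$$
\int\chi^2\,|\hat\ell'_x|^2\,d\sigma_f+O\big(S^4\Delta(h^\alpha_tx)\big).
$$
The error term has negligible integral by Lemma~\ref{lem:empirical}. The main term is at most a constant times
$$
S^{-2}+\ell_x\{|\theta|>30S\}+S^{-0.9}\sum_I\sup_{3I}|\hat\ell''_x|^2 .
$$
As in Gallagher's proof of the large sieve \cite{Ga}, the Sobolev inequality on each $3I$ gives
$$
\sum_I\sup_{3I}|\hat\ell''_x|^2\lesssim S\int_{|\lambda|\leq\Lambda+1}\big(|\hat\ell''_x|^2+S^{-2}|\partial_\lambda\hat\ell''_x|^2\big)d\lambda\lesssim S\,(\ell_x\otimes\ell_x)\{|\theta-\theta'|\leq1\}.
$$
For the last step, note that $\hat\ell''_x$ and $S^{-1}\partial_\lambda\hat\ell''_x$ are Fourier transforms of measures dominated by $30\ell_x$. Then majorize the indicator function of $[-\Lambda-1,\Lambda+1]$ by a multiple of $K_{1/(\Lambda+1)}$.

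On $M_S$ we have $m_\alpha\leq S^{0.01}m$. We integrate in $x$ and use \eqref{eq:cocycle} and Lemma~\ref{lem:spread}. The left side of \eqref{eq:goal} is then $O(S^{0.01-0.9+1-0.95})=O(S^{-0.84})$.
\end{proof}

\section{Spectral theory}\label{sec:spec}

\subsection{Local estimates}\label{ss:local}

Let $I_n(\lambda)$ be the dyadic interval of length $2^{-n}$ which contains $\lambda$. The geodesic shear shows that spectral measures have entropy dimension one.

\begin{thm}\label{thm:dim}
Let $f\in\cF(1)$ and $J=\{1/\Lambda\leq|\lambda|\leq\Lambda\}$. Then
$$
\int_J\log^+\big(2^n\sigma_f(I_n(\lambda))\big)\,d\sigma_f(\lambda)=o(n).
$$
\end{thm}

\begin{proof}
Fix an integer $p\geq1$; the constants in this proof do not depend on it. Let $Y=X$ and $T=2^k$, with $k$ large in terms of $p$, and let $0\leq r\leq2^p/T$. Corollary~\ref{cor:close} with $u=t_r-t$ gives
$$
\|R_rP_{e^{-r}t}f-P_tf\|_\alpha\lesssim\eta_k:=\varepsilon_k^{1/4}+2^{-ck}\qquad(0\leq t\leq T).
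$$
By Theorem~\ref{thm:erg}(b), $\sum_{k\leq n}\eta_k=o(n)$. Since $R_r$ is unitary, formula \eqref{eq:fejer}, Plancherel's theorem and the Cauchy--Schwarz inequality yield
$$
\int\big|F_k(\lambda)-e^r(\sigma_f*K_{e^{-r}T})(e^r\lambda)\big|\,d\lambda\lesssim\eta_k .
$$
The functions $\sigma_f*K_{e^{-r}T}$ are bounded by a constant times $\Phi=\sigma_f*(T/(1+T^2\lambda^2))$, and $\int\Phi\leq\pi$.

Let $I$ be a dyadic interval of length $2^{-k}$ which meets $J$, and let $I'\supset I$ be the dyadic interval of length $2^{p-k}$. Let $q(I')$ be the integral of $\Phi$ over the $4\Lambda|I'|$-neighbourhood of $I'$. Averaging over $r$ and using \eqref{eq:mass}, we obtain numbers $e(I)\geq0$ such that
$$
\sigma_f(I)\leq C2^{-p}q(I')+e(I),\qquad\sum_{I'}q(I')\lesssim1,\qquad\sum_Ie(I)\lesssim\eta_k .
$$
The ratio $2^p\sigma_f(I)/\sigma_f(I')$ never exceeds $2^p$. The intervals with $\sigma_f(I)\leq2e(I)$ have total mass $O(\eta_k)$, and for the others the ratio is at most $2Cq(I')/\sigma_f(I')$. Since $\log^+x\leq x$,
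$$
\int_J\log^+\frac{2^p\sigma_f(I_k(\lambda))}{\sigma_f(I_{k-p}(\lambda))}\,d\sigma_f(\lambda)\lesssim1+p\,\eta_k .
$$
Summing over $k=n,n-p,n-2p,\dots$ bounds the integral in the statement by $Cn/p+o(n)$. As $p$ is arbitrary, the theorem follows.
\end{proof}

\subsection{Absolute continuity}\label{ss:ac}

\begin{thm}\label{thm:ac}
The flow $\{h^\alpha_t\}$ has purely absolutely continuous spectrum on $L^2_0(M,m_\alpha)$.
\end{thm}

\begin{proof}
By density it is enough to consider $\sigma=\sigma_f$ for $f\in\cF(1)\cap L^2_0(M,m_\alpha)$. By ergodicity $\sigma(\{0\})=0$. So Theorem~\ref{thm:dim} shows that the dyadic intervals with $|I|=2^{-k}$ and $\sigma(I)>2^{\delta k/40}|I|$ have total mass $o(1)$. The remaining intervals contribute $O(2^{\delta k/40})$ to $F_k$ at each point. Hence $\int(F_k-2^{\delta k/20})^+d\lambda\to0$.

Fix $\Lambda$ and a large $k_0$. Put $C_0=2^{\delta k_0/20}$ and
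$$
\Psi=(F_{k_0}-C_0)^++\sum_{k\geq k_0}1_{B_k}|F_{k+1}-F_k| .
$$
By Theorem~\ref{thm:step}, $\int\Psi\,d\lambda\to0$ as $k_0\to\infty$. From now on we consider only dyadic intervals in $[-\Lambda,\Lambda)$ of length at most $2^{-\lfloor\delta k_0\rfloor}$. Suppose that $|I|=2^{-n}$ with $n>k_0$, and that all such intervals strictly containing $I$ are light. Then $I\subset B_k$ for $k_0\leq k<n$, so $F_n\leq C_0+\Psi$ on $I$. By \eqref{eq:mass},
\begin{equation}\label{eq:stop}
\sigma(3I)\lesssim\int_I(C_0+\Psi)\,d\lambda .
\end{equation}

Let $\mathcal M$ be the family of maximal intervals which are not light, and let $Z=[-\Lambda,\Lambda)\setminus\bigcup\mathcal M$. Formula \eqref{eq:stop} applies to every short enough dyadic interval which meets $Z$. So the restriction of $\sigma$ to $Z$ is absolutely continuous.

For $I\in\mathcal M$ we have
$$
\sigma(3I)\lesssim C_0|I|+\int_{3I}\Psi\,d\lambda .
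$$
This follows from \eqref{eq:stop} if $|I|<2^{-k_0}$, and from $\sigma(3I)\lesssim\int_{3I}F_{k_0}$ otherwise. But $C_0|I|\lesssim|I|^{0.95}$ while $\sigma(3I)>|I|^{0.9}$. Thus $\sigma(3I)\lesssim\int_{3I}\Psi$ when $k_0$ is large. Any finite family of intervals has a subfamily with the same union which covers each point at most twice. Therefore $\sigma(\bigcup\mathcal M)\lesssim\int\Psi\,d\lambda$. Letting $k_0\to\infty$, we see that the singular part of $\sigma$ vanishes on $[-\Lambda,\Lambda)$.
\end{proof}

\subsection{Maximal spectral type and multiplicity}\label{ss:mult}

Let $\varrho_{f,g}$ be the density of the absolutely continuous part of $\sigma_{f,g}$. It is the almost everywhere limit of the Fej\'er means. For any $f_1,\dots,f_d$ and almost every $\lambda$, the spectral multiplicity at $\lambda$ is at least the rank of the matrix $(\varrho_{f_a,f_b}(\lambda))$. As in \cite{FFK}, we look for functions which make this matrix non-singular.

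Fix a compact set $M_0$ with $m(M_0)>3/4$ and a point $x_0\in M$. Let $\eta>0$ be small compared with the injectivity radius near $M_0$ and $x_0$. Conjugation by $a_{\log N}$ turns $h_t$ into $h_{t/N}$, which gives the following fact for all $N\geq1$.
\begin{itemize}
\item[$(*)$] Suppose that $xh_t=xg$ and $|t|\leq\eta N$. If $xa_{\log N}$ is within $O(\eta)$ of $M_0$ and $a_{-\log N}\,g\,a_{\log N}$ is within $O(\eta)$ of the identity, then $h_t=g$ in $G$.
\end{itemize}

Let $\mathcal W$ be a small ball in a complement of $\mathfrak{sl}(2,\R)$ in the Lie algebra of $G$; for surfaces it is a point. Consider the flow-box $\mathcal B$ of points
$$
yh_t,\qquad y=x_0\exp(w)\,v_ra_s,\qquad w\in\mathcal W,\quad|r|,|s|,|t|<\eta .
$$
Its \emph{plaques} are the horocycle arcs on which $y$ is constant. In these coordinates $dm=d\varsigma(y)\,dt$, where $\varsigma$ has a density bounded above and below, and
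\begin{equation}\label{eq:fields}
U=\partial_t,\qquad X=\partial_s-t\partial_t,\qquad V=e^{-s}\partial_r+2t\partial_s-t^2\partial_t .
\end{equation}

Let $N$ be a large integer. We cut $\mathcal B$ into cells by dividing the range of $r$ into $N$ equal intervals and $\mathcal W$ into finitely many Borel pieces. If the pieces are small enough, any two points $x$, $xg$ of a cell are related by an element $g$ such that both $g$ and $a_{-\log N}\,g\,a_{\log N}$ are within $O(\eta)$ of the identity. We keep only the cells $C_i$ such that
$$
C_ia_{\log N}\cap M_0\neq\emptyset,\qquad m_\alpha(C_i)\leq4m(C_i)/m(\mathcal B).
$$
The flow $\{a_t\}$ is mixing by the Howe--Moore theorem, so for large $N$ these cells fill at least half of $\mathcal B$. They satisfy $m_\alpha(C_i)\lesssim1/N$. Since $\Ad(h_t)X=X-tU$, the conclusion $h_t=g$ of $(*)$ forces $|t|\lesssim\eta$. Therefore
\begin{equation}\label{eq:return}
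x,\ xh_t\in C_i,\quad|t|\leq\eta N\quad\Longrightarrow\quad\text{the arc from $x$ to $xh_t$ lies in one plaque.}
\end{equation}

Fix a smooth function $\psi\geq0$, not identically zero, with compact support in $(-\eta,\eta)$. Let $r_i$ be the midpoint of the $r$-interval of $C_i$. Define
$$
\varphi_i(yh_t)=\chi_i(y)\psi(t),\qquad\chi_i(y)=\psi(N(r-r_i))\,\psi(s)
$$
on $C_i$, and extend both functions by zero. By \eqref{eq:fields}, if $\psi$ is small in $C^1$ then $\sum z_i\varphi_i\in\cF(N)$ whenever all $|z_i|\leq2$. Put
$$
p_y(\lambda)=\int\psi(t)\,\alpha(yh_t)\,e^{-i\lambda\tau(y,t)}dt,\qquad
D_N(\lambda)=\frac1{2\pi}\int\sum_i\chi_i(y)^2\,|p_y(\lambda)|^2\,d\varsigma(y).
$$
For almost every $y$ the function $p_y$ is entire and $p_y(0)>0$. So for almost every $\lambda$ we have $p_y(\lambda)\neq0$ for almost every $y$. The weights $\sum\chi_i^2$ are at most $1$, and their integrals are bounded below. It follows that
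\begin{equation}\label{eq:lower}
\liminf_{N\to\infty}D_N(\lambda)>0\qquad\text{for almost every }\lambda .
\end{equation}

\begin{lemma}\label{lem:random}
Let $f=\sum z_i\varphi_i$, where the $z_i$ are independent copies of a centered random variable $z$ with $|z|\leq2$. As $N\to\infty$, the function $\varrho_{f,f}-\E|z|^2D_N$ tends to zero in measure on the product of $[-\Lambda,\Lambda]$ with the probability space.
\end{lemma}

\begin{proof}
Let $T_1=2^{k_1}$ be comparable to $N^{3/4}$. We first compute $F_{k_1}$, and then show that the later scales change it little.

\emph{The scale $T_1$.} The $\varphi_i$ have disjoint supports. By Plancherel's theorem and Bessel's inequality,
$$
\E\|F_{k_1}-\E F_{k_1}\|_{L^2}^2\lesssim\int_{-T_1}^{T_1}\sum_{i,j}|\langle P_t\varphi_i,\varphi_j\rangle|^2dt\lesssim T_1\max_j\|\varphi_j\|_\alpha^2\lesssim N^{-1/4}.
$$
By \eqref{eq:fejer},
$$
\E F_{k_1}(\lambda)=\frac{\E|z|^2}{2\pi T_1}\int\sum_i\Big|\int_0^{T_1}e^{-i\lambda t}\varphi_i(h^\alpha_tx)\,dt\Big|^2dm_\alpha(x).
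$$
If the sum over cells is replaced by the sum over the successive crossings of plaques, the right side becomes $\E|z|^2D_N*K_{T_1}$. By \eqref{eq:return} the two sums agree unless $\bar\tau(x,T_1)>\eta N$. By \eqref{eq:basic} this happens on a set of $m_\alpha$-measure $O(N^{-1/4})$. For each $x$, both sums have integral at most $2\pi T_1$ in $\lambda$. Finally,
$$
\|D_N*K_{T_1}-D_N\|_{L^1}\leq\int\big\||p_y|^2*K_{T_1}-|p_y|^2\big\|_{L^1}\,d\varsigma(y)\to0
$$
by dominated convergence. So $F_{k_1}-\E|z|^2D_N\to0$ in measure.

\emph{The scales $T=2^k\geq T_1$ with $S^3\leq N$.} Here $f\in\cF(T^{3/2})$. Let $\varphi'_i$ be the restriction of $\varphi_i$ to the plaques which the flow $h^\alpha$ crosses in time at most $S^{0.1}$, and let $f'=\sum z_i\varphi'_i$. The crossing time belongs to $L^2(\varsigma)$, so $\|f-f'\|_\alpha\lesssim S^{-0.05}$. This also bounds the total variation of $\sigma_f-\sigma_{f',f}$.

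Let $\vartheta T/2\leq|t|\leq3T$. For $r,r'\in[0,S/T^2]$, let $\Omega_{r,r'}$ be the set of $x\in M_S$ such that some $\varphi'_i$ is non-zero at both $h^\alpha_t(xv_r)$ and $h^\alpha_t(xv_{r'})$. By \eqref{eq:R} and independence,
$$
\E\|AP_tf'\|_\alpha^2\lesssim T^{-c}+\avg_{r,r'}m_\alpha(\Omega_{r,r'}).
$$
For $x\in\Omega_{r,r'}$ put $x'=xv_{r'}$, $x''=h^\alpha_tx'$ and $\theta=\Theta_{r-r'}(x',t)$. Apply Lemma~\ref{lem:shadow} at $x'$ to the move $v_{r-r'}$. Since $S/T=o(1)$ and $S/T^2=o(1/N)$, right translation by $b_{r-r'}(t')^{-1}$ maps $\{\varphi_i\neq0\}$ into $C_i$. So, outside a negligible set, both $x''$ and $h^\alpha_{-\theta+\epsilon}x''$ lie in $C_i$. By \eqref{eq:return}, one of the following then holds:
$$
|\theta|\leq S^{0.1}+1,\qquad|\theta|>30S,\qquad\bar\tau(x'',31S)-\bar\tau(x'',-31S)>\eta N .
$$
By Lemma~\ref{lem:spread} and the bound $m_\alpha\leq S^{0.01}m$ on $M_S$, the first two cases contribute $O(S^{-0.84})$ to the average. By \eqref{eq:interp} the law of $x''$ differs negligibly from $m_\alpha$ in total variation. So by \eqref{eq:basic} the third case contributes $O(S/N+T^{-c})=O(S^{-2})$. Lemma~\ref{lem:dual} now gives
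$$
\E\|F_{k+1}-F_k\|_{L^1}\lesssim S^{-1/200}.
$$

\emph{The scales with $S^3>N$.} Here $f\in\cF(S^3)$, so Theorem~\ref{thm:step} applies for every choice of the $z_i$. At most $O(S^{0.9})$ intervals of length $2^{-\lfloor\delta k\rfloor}$ fail to be light. Hence $[-\Lambda,\Lambda)\setminus B_k$ has Lebesgue measure $O(S^{-0.1})$.

All these bounds decay geometrically in $k$. Summing over $k\geq k_1$ shows that $\varrho_{f,f}-F_{k_1}\to0$ in measure.
\end{proof}

We can now prove the main result.

\begin{thm}\label{thm:main}
Let $M=\Gamma\backslash PSL(2,\R)$ for any lattice $\Gamma$, or more generally let $M=\Gamma\backslash G$ be as in Section~\ref{sec:def} and satisfy \eqref{eq:gap}. Let $\alpha\in W^{1/2}$ be positive almost everywhere. Then the time-change $\{h^\alpha_t\}$ has Lebesgue spectrum of countable multiplicity on $L^2_0(M,m_\alpha)$.
\end{thm}

\begin{proof}
After rescaling time we may assume that $\int\alpha\,dm=1$. By Theorem~\ref{thm:ac} it remains to show that, for all $d$ and $\Lambda$, the set $Z$ of points in $[-\Lambda,\Lambda]$ of multiplicity less than $d$ has Lebesgue measure zero.

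Let $f_a=\sum_jz_j^a\varphi_j$ for $1\leq a\leq d$, where the $z_j^a$ are independent uniform signs. Apply Lemma~\ref{lem:random} to $f_a$, and to $f_a\pm f_b$ and $f_a\pm if_b$ for $a\neq b$. By polarization, the matrix $(\varrho_{f_a,f_b})-D_N\mathrm{Id}$ tends to zero in measure. Almost everywhere on $Z$ the matrix $(\varrho_{f_a,f_b})$ is singular, so the difference has norm at least $D_N$. Thus $D_N\to0$ in measure on $Z$. By \eqref{eq:lower}, $Z$ has measure zero.
\end{proof}

\section{Time-changes below the critical regularity}\label{sec:example}

\begin{thm}\label{thm:example}
Let $M=\Gamma\backslash PSL(2,\R)$ be compact. There is a strictly positive function $\alpha$, which belongs to $C^\beta(M)$ and hence to $W^\beta$ for all $\beta<1/2$, such that $\{h^\alpha_t\}$ has a non-constant measurable eigenfunction.
\end{thm}

We shall make $\tau(x,t)$ cohomologous to the number of visits to a cross-section, which is an integer. To obtain H\"older bounds we need a cross-section whose boundary is seldom approached by any horocycle arc, and we choose it at random.

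Take $M_0=M$ in \S\ref{ss:mult} and let $\Sigma=\{x_0v_ra_s:|r|,|s|<\eta\}$. We call \emph{hits} the intersections of a horocycle arc with $\Sigma$. By $(*)$ with $N=T/\eta$, the $r$-coordinates of the hits of an arc of length $T$ are $\eta^2/T$-separated.

Let $\xi_{j,i}$ be independent and uniform in $[0,1]$. Put
$$
\zeta(r)=\sum_{j\geq j_1}2^{-j}\sum_{i\in\Z}\xi_{j,i}\,(1-|2^jr-i|)^+,
$$
with $j_1$ so large that $0\leq\zeta\leq\eta/4$. The function $\zeta$ has modulus of continuity $O(\epsilon\log(1/\epsilon))$. Let
$$
\Omega=\{|r|<\eta/2,\ \zeta(r)-\eta/2<s<\zeta(r)\}\subset\Sigma .
$$

\begin{lemma}\label{lem:hits}
Almost surely the following holds for every $\epsilon>0$. Each horocycle arc of length $2T$ has $O_\epsilon(T^\epsilon)$ hits within distance $1/T$ of $\partial\Omega$.
\end{lemma}

\begin{proof}
By separation, the sides $r=\pm\eta/2$ account for $O(1)$ hits. The other two sides are treated alike, so we consider the graph of $\zeta$. Fix an integer $p\geq4$ and put $q=40p$. For a fixed arc of length $T+2$, call a hit $(r,s)$ \emph{close} if $|s-\zeta(r)|\leq2T^{-1-2/p}$.

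Let $d=T^{-l/p}$ with $1\leq l\leq p$, and consider $q$ hits whose $r$-coordinates are $d$-separated. Choose $j$ with $d/8\leq2^{-j}\leq d/4$. For each of these hits, some tent function of generation $j$ is at least $1/2$ at that hit and vanishes at the others. Condition on all the coefficients except the $q$ so selected. We see that the $q$ hits are all close with probability $O((T^{-1-2/p}/d)^q)$.

An $r$-interval of length $dT^{1/p}$ contains $O(dT^{1+1/p})$ hits. So, outside an event of probability $O(T^{1-q/p})=O(T^{-39})$, for every $l$ no interval of the grid of mesh $dT^{1/p}$ contains $q$ close $d$-separated hits. The close hits in such an interval are then covered by $3q$ intervals of the grid of mesh $d$. By induction on $l$, all close hits are covered by $O((3q)^p)$ intervals of length $1/T$. Hence there are $O_p(1)$ of them.

Apply this to the arcs through the $O(T^{30})$ points of a $T^{-10}$-net of $M$, for dyadic $T$, and use the Borel--Cantelli lemma. Every arc of length $T$ stays within $O(T^{-8})$ of one of these arcs. Thus, almost surely, for all large dyadic $T$ every arc of length $T$ has $O_p(1)$ hits with $|r|\leq3\eta/4$ and $|s-\zeta(r)|\leq T^{-1-2/p}$.

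Finally, a hit within $1/T$ of the graph satisfies $|s-\zeta(r)|\lesssim T^{-1}\log T$. Cut an arc of length $2T$ into $O(T^{3/p})$ arcs of dyadic length $T'$ comparable to $T^{1-3/p}$. Since $T'^{-1-2/p}\gtrsim T^{-1+1/p}$, each of them has $O_p(1)$ such hits. As $p$ is arbitrary, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:example}]
Fix $\Omega$ as in Lemma~\ref{lem:hits}. Let $\kappa$ be a smooth probability density supported in $[-1,1]$, with $\kappa(0)>0$. Put $\kappa_1(t)=1_{t>0}-\int_{-\infty}^t\kappa$; it is also supported in $[-1,1]$. For $q\in C^\infty_c(\Sigma)$ define
$$
[q]_T(x)=\frac1T\sum_{t:\,xh_t\in\Sigma}q(xh_t)\,\kappa(t/T),\qquad
\{q\}_T(x)=\sum_{t:\,xh_t\in\Sigma}q(xh_t)\,\kappa_1(t/T).
$$
The function $[q]_T$ is smooth. Integrating term by term gives, for $u>0$,
\begin{equation}\label{eq:cob}
\int_0^u[q]_T(xh_t)\,dt=\{q\}_T(xh_u)-\{q\}_T(x)+\sum_{0<t\leq u:\,xh_t\in\Sigma}q(xh_t).
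\end{equation}
Let $T_j=2^j$ and $N_j=j^42^j$, and let $q_j$ be a mollification of $1_\Omega$ at scale $1/N_j$. For large $j_0$ put
$$
\alpha=[q_{j_0}]_{T_{j_0}}+\sum_{j\geq j_0}[q_{j+1}-q_j]_{T_j},\qquad
w=\{q_{j_0}\}_{T_{j_0}}+\sum_{j\geq j_0}\{q_{j+1}-q_j\}_{T_j}.
$$

The function $q_{j+1}-q_j$ is supported within $1/N_j$ of $\partial\Omega$. By Lemma~\ref{lem:hits}, the $j$-th term of the series for $\alpha$ is $O(T_j^{\epsilon-1})$. Suppose that $x$ moves at unit speed and $|t|\leq T_j$. The formulas for $\Ad(h_{-t})$ show that a hit $xh_t$ moves in $\Sigma$ at speed $O(T_j)$, and that its time $t$ changes at speed $O(T_j^2)$. So the $j$-th term has Lipschitz constant $O(T_j^\epsilon N_j)$. Its $C^\beta$ norm is therefore $O(j^4T_j^{\epsilon-1+2\beta})$, and $\alpha\in C^\beta(M)$ for all $\beta<1/2$.

The horocycle flow is minimal \cite{He}, so all orbits visit a fixed open subset of $\Omega$ with uniformly bounded gaps. Hence $[q_{j_0}]_{T_{j_0}}$ has a positive lower bound which does not depend on $j_0$. The series tends uniformly to zero as $j_0\to\infty$. Thus $\alpha>0$ for large $j_0$.

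The $1/N_j$-neighbourhood of $\partial\Omega$ has area $O(j/N_j)$. So the $j$-th term of $w$ is supported on a set of measure $O(jT_j/N_j)=O(j^{-3})$, and $w$ is a finite sum almost everywhere. Almost every orbit avoids $\partial\Omega$, and $q_j\to1_\Omega$ outside $\partial\Omega$. Summing \eqref{eq:cob}, we find that for almost every $(x,u)$,
$$
\tau(x,u)-w(xh_u)+w(x)\in\Z .
$$
Therefore $\phi=e^{2\pi iw}$ satisfies $\phi\circ h^\alpha_t=e^{2\pi it}\phi$. Normalizing the average of $\alpha$ only rescales the eigenvalue.
\end{proof}

\end{document}
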